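\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\I}{\mathbb I}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Critical exponents of positive catalytic systems,\\ via first passage matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all critical exponents of generating functions defined by positive systems of polynomial equations with one catalytic variable. The order and the number of equations are arbitrary, boundary terms are allowed, and no irreducibility or aperiodicity is assumed. The exponent is $3/2$, or a number $(2/3)^i(3/4)^j<1$, or a negative number $-m/6^k$, and each of these values occurs. The proof replaces the zeros of the kernel by the first passage matrix of a Markov additive random walk, and substitutes matrices for the catalytic variable. As an application, no positive system counts Gessel excursions or critical Ising triangulations.
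\end{abstract}

\noindent AMS Subject classification: Primary 05A16; Secondary 60J10\\
Keywords: catalytic variable; critical exponents; Jordan chains; Markov additive processes

\section{Introduction}
Equations with one catalytic variable are a standard tool for counting planar maps, lattice paths and parking configurations. They go back to Tutte \cite{tutte}, and their solutions are algebraic \cite{bmj,ny}. An algebraic series has a rational \emph{critical exponent} $\alpha$, which corresponds to coefficients of order $\rho^{-n}n^{-1-\alpha}$. Algebraicity alone puts no further restriction on $\alpha$, but positivity of the equations does. Without a catalytic variable the situation is fully understood. Irreducible non-linear systems have $\alpha=1/2$ by the Drmota--Lalley--Woods theorem \cite[Thm.\ VII.6]{fs}, and Banderier and Drmota \cite{bd15} showed that arbitrary positive systems have the exponents $2^{-k}$ and $-m2^{-k}$.

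Here we ask the same question for positive \emph{catalytic} systems. Earlier work concerns special classes. For one equation of order one, Drmota, Noy and Yu \cite{dny} obtained $\alpha=1/2$ in the linear and $\alpha=3/2$ in the non-linear case. Drmota and Hainzl \cite{dh} treated order two under a non-degeneracy condition, and raised the cases of higher order and of systems. Contat and Curien \cite{cc} proved $\alpha=3/2$ for one non-linear equation of any order, under connectivity and aperiodicity assumptions. Banderier and Drmota \cite{bd26} treated linear systems, and recorded non-linear systems as unsolved.

We give the complete list of exponents for all positive systems. It is longer than the results above suggest: the operation $\alpha\mapsto\alpha/2$ behind the dyadic list splits into two independent operations, $\alpha\mapsto2\alpha/3$ and $\alpha\mapsto3\alpha/4$. On the other hand, $3/2$ is the only exponent exceeding $3/4$.

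Our starting point is an idea of D'Auria, Ivanovs, Kella and Mandjes \cite{dikm}. They showed that the Jordan chains of the matrix exponent of a spectrally negative Markov additive process are those of its first passage generator. This allowed them to eliminate the zeros of a determinant, whatever their multiplicities, and to prove that the equations for unknown boundary constants are non-degenerate. The kernel of a catalytic system is the exponent of a skip-free Markov additive walk, and we use the idea in both ways. Replacing the zeros by the first passage matrix preserves positivity, so that we can argue by induction over the components of a system. The non-degeneracy lets us apply the implicit function theorem at a critical point.

Section 2 introduces a class of series whose exponents are under control. Section 3 contains the main result, Theorem~\ref{main}, and reduces it to a statement on non-linear components. The technique for these is described in Section 4 and carried out in Section 5. In Section 6 we construct systems with prescribed exponents.

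Some ingredients are known, and we indicate them here. The lattice factorization in Section 1.2 is classical \cite{neuts,ght}. For a single equation, the underlying random walk, the last inequality in (\ref{dom}), and the exponents $1/2$ and $3/2$ in the catalytic variable appear in \cite{cc}. An equation of order one with singular coefficients is studied in \cite{chen}. The exponent $2/3$ is familiar from block-weighted maps \cite{fleurat}, and induction over components is the strategy of \cite{bd15}. The main difficulty in our setting is that each component receives from the earlier ones coefficients which are singular in both variables, while boundary terms feed later components back into earlier ones.

\subsection{Positive catalytic systems}
For $S=\sum_nS_nu^n$ let $\Delta S=(S-S_0)/u$. A \emph{positive catalytic system} for $F_i(z,u)=\sum_nF_{i,n}(z)u^n$ has the form
\begin{equation}\label{sys}
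F_i=f_i(u)+z\,Q_i\big(z,u,(\Delta^jF_l)_{l\le d,\,j\le k},(F_{l,j})_{l\le d,\,j\le k}\big),\qquad i=1,\dots,d,
\end{equation}
where $f_i$ and $Q_i$ are polynomials with non-negative real coefficients. We use the following theorem of Notarantonio and Yurkevich \cite{ny}, which extends \cite{bmj}. For polynomials $f_i,Q_i$ over any field $\Bbbk$ of characteristic zero, (\ref{sys}) has a unique solution in $\Bbbk[u][[z]]^d$, and this solution is algebraic over $\Bbbk(z,u)$. The boundary terms are covered because $F_{l,j}=\Delta^jF_l-u\Delta^{j+1}F_l$.

A non-polynomial algebraic series $f(z)$ with non-negative coefficients is singular at its radius of convergence $\rho\in(0,\infty)$. Its \emph{critical exponent} is the smallest exponent outside $\{0,1,2,\dots\}$ in its Puiseux expansion in powers of $1-z/\rho$.

\subsection{First passage matrix}
From now on series have coefficients in $[0,\infty]$, and $\succeq$ denotes coefficientwise comparison. The solution of a positive fixed point equation is always the least one, obtained by iteration from $0$. By uniqueness this agrees with the solution of (\ref{sys}). By monotone convergence, least solutions commute with substitution, and may be computed by eliminating one group of unknowns at a time.

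Let $A(u)=\sum_jA_ju^j$ be a square matrix indexed by a finite set $E$. Consider paths on $E\times\Z$ in which a step from $(a,n)$ to $(b,n+1-j)$ has weight $(A_j)_{ab}$; only steps of non-zero weight are allowed. We call $n$ the \emph{level}, and the change of level the \emph{gain} of the corresponding walk on $E$. Let $T$ be the weight matrix restricted to levels $n\ge0$, so that $TY=\Delta(AY)$.

Let $R_{ab}$ be the total weight of the paths from $(a,0)$ to $(b,1)$ which stay at positive levels after the start. Thus $R$ is the first passage matrix of the time-reversed walk. Since levels increase by at most one, the analogous paths to level $m$ have weight $R^m$, and $R$ is the least solution of
\begin{equation}\label{R}
R=\sum_{m\ge0}R^mA_m .
\end{equation}
Define
\[
\Delta_RS=\sum_{k,m\ge0}u^kR^mS_{k+m+1},\qquad B=\Delta_RA .
\]
The solution of $Y=\Delta(S+AY)$ is $\sum_iT^i\Delta S$. Cutting each path when it first returns to or below its initial level shows that it is also the solution of
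\begin{equation}\label{ladder}
Y=\Delta_RS+BY .
\end{equation}
Finally, (\ref{R}) gives $A(u)-R=(u\I-R)B(u)$ wherever the series converge. Hence the \emph{kernel} factorizes:
\begin{equation}\label{WH}
K(u):=u\I-A(u)=(u\I-R)(\I-B(u)).
\end{equation}
Where $\I-B$ is invertible, the left Jordan chains of $K$ are therefore those of $R$. This is the lattice counterpart of the main theorem of \cite{dikm}.

\section{Preliminaries}
Put $\M=\{(2/3)^i(3/4)^j:i,j\ge0\}$, and note that $1/2\in\M$. Let $\PP$ be the field of convergent Puiseux series in $\ep$, regarded as germs at $0+$. Let $\LL$ be the subfield of series whose exponents all lie in $\Z[1/6]$. An \emph{arc} is a real vector $\bw(\ep)$ over $\LL$ which tends to a point $\bw_*$ with positive finite coordinates and satisfies $\bw(\ep)\le\bw_*$. We write $\W_r$ for the Banach algebra of complex series in $u$ with norm $\|S\|_r=\sum|S_n|r^n$.

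Let $f(t)=\sum f_nt^n$ be finite at $t_*>0$. With $\varphi_1(x)=1-e^{-x}$ and $\varphi_2(x)=e^{-x}-1+x$, put
\[
d_if(x)=\sum_nf_nt_*^n\varphi_i(nx),\qquad i=1,2 .
\]
These are the first two Taylor remainders of $f(t_*e^{-x})$, up to sign. Estimates for them always refer to $x\downarrow0$. We say that $f$ has \emph{type} $\alpha\in(0,1)$ at $t_*$ if $d_1f\asymp x^\alpha$, type $3/2$ if $d_2f\asymp x^{3/2}$, and type $\infty$ if it converges beyond $t_*$. A non-constant series of type $\alpha$ has $d_1f\asymp x^{\alpha\wedge1}$.

\begin{definition}
A series $f(\bw)$ in $m$ variables is \emph{tame} if
\begin{itemize}
\item[(T1)] the map $f:(0,\infty)^m\to[0,\infty]$ is semialgebraic;
\item[(T2)] at each positive point where $f$ is finite, it has in each variable separately a type in $(\M\setminus\{1\})\cup\{3/2,\infty\}$;
\item[(T3)] $f(\bw(\ep))\in\LL$ for every arc along which $f$ is finite for $\ep>0$.
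\end{itemize}
\end{definition}
Note that (T1) already implies $f(\bw(\ep))\in\PP$. Polynomials are tame.

\begin{lemma}\label{tame}
(a) Substituting non-zero tame series into a tame series gives a tame series.

(b) If the series $\Psi_i(\bw,\boldsymbol y)$ are tame and the solution of the finite system $\boldsymbol y=\Psi(\bw,\boldsymbol y)$ has no zero component, then this solution is tame.
\end{lemma}
\begin{proof}
Property (T1) follows from the Tarski--Seidenberg theorem in both cases.

(a) Let $h=f(g_1,\dots,g_m)$, and vary a single variable $t$. Discard the indices for which $g_k$ is constant or $f$ does not involve the $k$-th variable. Write $g_k(t_*e^{-x})=g_k(t_*)e^{-x_k}$, so that $x_k\asymp d_1g_k$. Since $\varphi_i(\sum_ky_k)\asymp\sum_k\varphi_i(y_k)$ uniformly in $y_k\ge0$,
\begin{equation}\label{first}
d_1h(x)\asymp\sum_kd_1^{(k)}f(x_k),
\end{equation}
where the superscript indicates the variable. If one of the types involved is below $1$, then $h$ has a type in $\M\setminus\{1\}$. Otherwise all first derivatives are finite, and in the same way
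\begin{equation}\label{second}
d_2h=\sum_k\partial_kf\cdot d_2g_k+e+O(x^2),\qquad e\asymp\sum_kd_2^{(k)}f .
\end{equation}
So $h$ has type $3/2$ if one of the types involved is $3/2$. If all are $\infty$, then so is that of $h$, because domains of convergence are logarithmically convex.

For (T3), the germs $g_k(\bw(\ep))$ form an arc unless some of them tend to infinity. In those variables $f$ is entire and semialgebraic, hence a polynomial. Its coefficients lie in $\LL$ by interpolation at constant values.

(b) By elimination and (a) it suffices to treat one equation $y=\sum_n\Psi_n(t)y^n$. Let $y_*=y(t_*)<\infty$, assume that $y$ is not constant, and write $y=y(t_*e^{-x})=y_*e^{-x'}$. Minimality gives $\mu:=\partial_y\Psi(t_*,y_*)\le1$, and shows that $\Psi$ is non-linear in $y$ if $\mu=1$. The quantity $G=\Psi(t_*,y)-y$ has the two expressions
\begin{align*}
G&=(1-\mu)(y_*-y)+\sum_{n\ge2}\Psi_n(t_*)y_*^n\big(\varphi_2(nx')-n\varphi_2(x')\big)\\
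&=\sum_nd_1\Psi_n(x)\,y_*^ne^{-nx'} .
\end{align*}
The bracket is comparable to $\varphi_2(nx')$. Hence $G\asymp(x')^\theta$, where $\theta=1$ if $\mu<1$ and $\theta\in\{3/2,2\}$ otherwise. Moreover,
\[
G\asymp\sum_nd_1\Psi_n(x)y_*^n .
\]
Indeed, the right side is at least $G$. Its terms with $nx'\le1$ sum to at most $eG$ by the second expression, and the others to $O(G)$ by the first. So if $\Psi$ has type $\alpha$ in $t$, then $x'\asymp x^{(\alpha\wedge1)/\theta}$. This proves (T2) unless $\mu<1$ and $\alpha>1$. In that case (\ref{second}) gives $(1-\mu)d_2y=e+O(x^2)$. Thus $y$ has type $3/2$, unless $\Psi$ has type $\infty$ in both variables. Then $y$ has type $\infty$ by the implicit function theorem and Pringsheim's theorem.

Now take an arc. If $\Psi$ is linear in $y$, then $y=\Psi_0/(1-\Psi_1)\in\LL$. Otherwise $y\ge\Psi_ny^n$ for some $n\ge2$ with $\Psi_n\ne0$, so $y_*=y(\bw_*)$ is finite. Suppose that the germ $y=y(\bw(\ep))$ is not in $\LL$. By (T2) and (\ref{first}), $y_*-y\asymp\ep^\beta$ with $\beta\in\Z[1/6]$. So the first exponent $\gamma\notin\Z[1/6]$ of $y$ exceeds $\beta$.

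Put $H(v)=v-\Psi(\bw(\ep),v)$. The function $H'$ is concave and strictly decreasing, with $H'(y_*)\ge0$. Therefore
\[
|H'(v)-H'(y)|\le H'(y)\,|v-y|/(y_*-y),\qquad v\le y_*,
\]
and $H(v)\sim H'(y)(v-y)$ whenever $v-y=o(\ep^\beta)$. Let $v_1\in\LL$ be the part of $y$ with exponents below $\gamma$, and let $v_2=v_1+\ep^{\gamma'}$ with $\gamma'\in(\beta,\gamma)\cap\Z[1/6]$. Then $H(v_1)/H(v_2)$ belongs to $\LL$ but has order $\gamma-\gamma'$, a contradiction.
\end{proof}

For a polynomial system with tame coefficients the restriction in (b) is immaterial, since zero components can be deleted.

\begin{lemma}\label{alg}
(a) An algebraic series with non-negative coefficients satisfies (T1).

Let $S(\bw,u)$ be algebraic, let $S$ and all $S_n$ be tame, and let $r>0$ be smaller than the radius of convergence of $S(\bw_*,\cdot)$.

(b) The type of $S(\cdot,r)$ at $\bw_*$ in a given variable does not depend on $r$. For some $L$ we have $d_iS(\cdot,r)\asymp\sum_{n<L}d_iS_n$ for $i=1$, and also for $i=2$ if the type exceeds $1$.

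(c) Along an arc tending to $\bw_*$, $S$ is a holomorphic $\W_r$-valued function of $\ep^{1/6^k}$, for some $k$.
\end{lemma}
\begin{proof}
(a) For a non-polynomial series, the radius of convergence along a positive ray is continuous in the direction. It is algebraic by Pringsheim's theorem. Continuous algebraic functions on open semialgebraic sets are semialgebraic. This applies first to the radius and then to the series, whose boundary values are monotone limits.

(b) Assume that $S$ depends on the variable, and let $\alpha(r)$ be the type. As $\log d_iS$ is convex in $\log r$, the function $\alpha(r)\wedge1$ is concave in $\log r$. It has countable range, so it is constant. If it equals $1$, the same argument applies to $\alpha(r)\wedge2$. For $r'$ slightly larger than $r$, the terms with $n\ge L$ contribute at most $(r/r')^Ld_iS(\cdot,r')$. This proves the second claim.

(c) With $\ep=\zeta^q$ for a suitable $q$, the function $S$ satisfies a squarefree polynomial equation over $\C\{\zeta\}[u]$. The product of its discriminant and leading coefficient is $\zeta^l(D(u)+O(\zeta))$ with $D\ne0$. Take a thin annulus just outside $|u|=r$ on which $D$ does not vanish. The roots form an unramified covering of the product of this annulus with a punctured $\zeta$-disc.

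The root $S$ is single-valued in $u$, so after enlarging $q$ it is single-valued on the product. It is meromorphic at $\zeta=0$ and bounded for $\zeta>0$, hence holomorphic. Cauchy's formula gives a convergent expansion in $\W_r$. Each exponent of $\ep$ in it occurs in some $S_n$, so it lies in $\Z[1/6]\cap q^{-1}\Z$.
\end{proof}

\section{The Set of Critical Exponents}
\begin{theorem}\label{main}
Let $F$ solve a positive catalytic system. Let $f(z)$ be one of the series $F_{i,n}(z)$, or $F_i(z,r)$ with $r>0$, and suppose that $f$ is not a polynomial. Then the critical exponent of $f$ belongs to
\[
\Big\{\frac32\Big\}\ \cup\ \Big\{\Big(\frac23\Big)^i\Big(\frac34\Big)^j:\ i,j\ge0,\ i+j\ge1\Big\}\ \cup\ \Big\{-\frac m{6^k}:\ m\ge1,\ k\ge0\Big\},
\]
and all exponents of its Puiseux expansion at $\rho$ lie in $\Z[1/6]$. Conversely, every number in this set is the critical exponent of $F_{1,0}$ for some positive catalytic system.
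\end{theorem}

Tameness alone is too weak for an induction, since (\ref{R}) evaluates a series at a matrix. We strengthen it accordingly. Call a square matrix \emph{aperiodic} if every strongly connected component of its graph which contains a cycle is aperiodic.

\begin{definition}
A series $S(\bw,u)$ is \emph{admissible} if, for every aperiodic matrix $X$ whose non-zero entries are distinct new variables, all entries of $S(X)=\sum_nS_n(\bw)X^n$ are tame.
\end{definition}
If $S$ is admissible, then $S$ and all $S_n$ are tame: take $X=(u)$, or a nilpotent Jordan block.

\begin{lemma}\label{adm}
(a) The admissible series include $u$ and the tame series in $\bw$. They are closed under sums, products, and solution of finite polynomial systems with admissible coefficients.

(b) If $R(\bw)$ is an aperiodic matrix of tame series and $S$ has admissible entries, then so has $\Delta_RS$. In particular, $\Delta$ preserves admissibility.
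\end{lemma}
\begin{proof}
The map $S\mapsto S(X)$ respects sums, products and increasing limits. So it turns a finite polynomial system into a finite polynomial system for matrix entries, and Lemma~\ref{tame} gives (a).

For (b), let $X'$ be a matrix of variables with the same zero entries as $R$. Join the graphs of $X$ and $X'$ by one arc, from $b$ to $a'$. The resulting matrix $X''$ is aperiodic. For scalar $S$, the $(a,b')$ entry of $S(X'')$ is the variable of the new arc times
\[
\sum_{k,m}(X^k)_{ab}(X'^m)_{a'b'}S_{k+m+1}.
\]
Set the new variable to $1$ and substitute $R$ for $X'$. The operator $\Delta$ is the case $R=0$.
\end{proof}

We next bring (\ref{sys}) to a normal form. Take the $\Delta^jF_l$ as unknown series $Y_a$, and the boundary terms as scalar unknowns $\bg$. Since $S=\Delta(uS)$, the system becomes
\begin{equation}\label{normal}
Y=\Delta P(z,\bg,u,Y),\qquad \bg=P^0\big(z,\bg,(Y_{a,n})_{n\le n_0}\big),
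\end{equation}
with positive polynomials $P,P^0$. Consider the walks defined by the matrix $\partial_yP$ at the solution. We call the strongly connected components of its graph \emph{blocks}, and the greatest common divisor of the gains of the closed walks in a block its \emph{period}.

Let $p$ be a common multiple of the non-zero periods, and write $Y_a(u)=\sum_{i<p}u^iY_{(a,i)}(u^p)$. This only renames the coefficients, and gives a system of the form (\ref{normal}) in the variable $u^p$. Its closed walks are the old ones whose gain is divisible by $p$. At each vertex of a block of non-zero period there are closed walks with gains $e$ and $e+p$, for some $e$. Hence there are closed walks with gains $pe$ and $pe+p$. So all new periods are $0$ or $1$.

Now replace each unknown which is a polynomial in the catalytic variable by its non-zero coefficients, add these to $\bg$, and delete the zero components of $\bg$. This removes whole blocks, because a series which depends on a non-polynomial one is non-polynomial. We may thus assume that
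\begin{equation}\label{assume}
\text{no $Y_a$ is a polynomial in $u$, no $g_j$ is zero, and all periods are $0$ or $1$.}
\end{equation}

From now on $\bw=(z,\bg)$ are free variables and $Y(\bw,u)$ solves the first equation in (\ref{normal}). By positivity, (\ref{assume}) is unaffected. The terms of $P$ without a factor $z$ create no cycles. So repeated substitution gives a system (\ref{sys}) over $\R(\bg)$, and $Y(\bw,u)$ is algebraic.

Order the blocks so that each depends only on itself and earlier ones. The equations of one block read
\begin{equation}\label{block}
Y=\Delta\Phi(\bw,u,Y),\qquad A=\partial_y\Phi(\bw,u,Y),
\end{equation}
where $Y$ now denotes the unknowns of that block. The coefficients of the polynomial $y\mapsto\Phi(\bw,u,y)$ are algebraic series, which we call the \emph{inputs}. A block is \emph{ascending} if it has a closed walk of positive gain.

\begin{proposition}\label{nonlin}
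If an ascending block is non-linear in $y$ and has admissible inputs, then its solution is admissible.
\end{proposition}
This is proved in Section 5.

\begin{proof}[Proof of Theorem~\ref{main}]
We show by induction over the blocks that all $Y_a$ are admissible. The inputs of the next block are admissible by Lemma~\ref{adm}, and Proposition~\ref{nonlin} leaves two cases.

\emph{Linear ascending blocks.} Here $\Phi=S+Ay$, and the period is $1$. The matrix $R$ is aperiodic. Indeed, if $a$ lies on a cycle of $R$, then $(a,0)$ is joined through positive levels to $(a,n)$ for arbitrarily large $n$. We may append either of two closed walks whose gains differ by one. So (\ref{R}) is a system with tame right-hand sides for the non-zero entries of $R$, and $R$ is tame by Lemma~\ref{tame}. Now apply Lemma~\ref{adm} to (\ref{ladder}).

\emph{Blocks which are not ascending.} Let $M_b$ be a large constant plus the largest gain of a walk ending at $b$. Then $(A_j)_{ab}\ne0$ implies $j+M_b\ge M_a+1$, and $M_b+M_{b'}\ge M_a+1$ for all $a,b,b'$. Write $Y_a=L_a+u^{M_a}Z_a$ with $\deg_uL_a<M_a$. Every term of $\Phi_a(\bw,u,Y)$ which contains $Z$ has a coefficient divisible by $u^{M_a+1}$. So the non-zero coefficients of $L$ solve a finite polynomial system with tame coefficients. Then $Z$ solves a finite polynomial system with admissible coefficients, and Lemma~\ref{adm} applies.

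The second equation in (\ref{normal}) now has tame right-hand sides. By Lemma~\ref{tame}, $\bg(z)$ is tame, and then so is $f$. Property (T3) with $z=\rho(1-\ep)$ shows that all Puiseux exponents lie in $\Z[1/6]$. This settles the case $f(\rho)=\infty$. If $f(\rho)<\infty$, the type of $f$ at $\rho$ is finite and equals the critical exponent, so (T2) applies. The converse is proved in Section 6.
\end{proof}

\begin{corollary}
No series $F_{i,n}(z)$ or $F_i(z,r)$ defined by a positive catalytic system has coefficients of order $\rho^{-m}m^{-7/3}$.
\end{corollary}
Indeed, the critical exponent would be $4/3$. This applies to the series counting Gessel excursions by half-length \cite{kkz}, although it is algebraic \cite{bk}. It also applies to Ising-weighted triangulations at the critical temperature \cite{ams}.

\section{The Technique}
To prove Proposition~\ref{nonlin} we
\begin{itemize}
\item reduce evaluation at a matrix to evaluation of derivatives at its Perron roots,
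\item regard (\ref{block}) as the finite equation $uY=\Phi-c$ with an unknown boundary vector $c$,
\item determine $c$ by the implicit function theorem, using (\ref{WH}) in the critical case,
\item read upper bounds from the resulting formulas, and lower bounds from positivity.
\end{itemize}
The first step is the following lemma.

\begin{lemma}\label{jordan}
Suppose that all $S_n(\bw)$ and all $\sum_{n\ge l}(n+1)^jS_n(\bw)u^n$, $j,l\ge0$, satisfy (T2). Then the entries of $S(X)$ satisfy (T2) for every aperiodic $X$.
\end{lemma}
\begin{proof}
Choose $L$ so that the irreducible diagonal blocks of $X$ have positive powers from the $L$-th on. Classify paths by the arcs they use between blocks and by their sojourns of length less than $L$. An entry of $S(X)$ becomes a finite sum of monomials times series
\[
\sum_{n_1,\dots,n_k\ge L}(X_1^{n_1})_{a_1b_1}\cdots(X_k^{n_k})_{a_kb_k}\,S_{n_1+\dots+n_k+l},
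\]
with distinct primitive blocks $X_i$. The case $k=0$ is a single coefficient. Otherwise let $\lambda_i$ be the Perron root of $X_i$ at the given point, and let their maximum $\lambda$ be attained $j+1$ times. The weight of $S_n$, $n\ge kL+l$, is then comparable to $(n+1)^j\lambda^n$. This settles the variables $\bw$.

In a variable of a block with $\lambda_i<\lambda$ the type is $\infty$. If $\lambda_i=\lambda$, the degree $N$ of the variable in the weight of $S_n$ is at most $n$, and its weighted mean is of order $n$. Hence the means of $\varphi_1(Nx)$ and $\varphi_2(Nx)$ are comparable to $\varphi_1(nx)$ and $\varphi_2(nx)$ for large $n$. The type is therefore that of $\sum_{n\ge kL+l}(n+1)^jS_nu^n$ at $u=\lambda$.
\end{proof}

In the last step we use a \emph{comparison principle}. Let $G(t)$ be a series with non-negative coefficients and values in a finite sum of spaces $\W_r$ and $\C$, and let the series $\|G(t)\|$ have type $\alpha$. Suppose that $f(t)$ is a holomorphic function of $G(t)$ for $t\le t_*$ near $t_*$. Taylor's formula gives $d_1f\lesssim d_1\|G\|$ and $d_2f\lesssim d_2\|G\|+x^2$. If $\alpha=\infty$, then $f$ has type $\infty$ by Pringsheim's theorem. So $f$ has type $\alpha$ as soon as $d_if\gtrsim d_i\|G\|$.

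\section{Non-linear Blocks}
Throughout this section (\ref{block}) is as in Proposition~\ref{nonlin}, and $\Sigma(\bw,u)$ is the sum of its inputs.

\subsection{A priori bounds}
By (\ref{assume}) and non-linearity, some entry of $A$ has unbounded degree. So closed walks have gains of both signs, and every integer is the gain of a walk from $a$ to $b$. Hence there is $M\ge1$ such that any two states of level at least $M$ are joined through non-negative levels. Call these states \emph{high}. It suffices to prove that $\Delta^MY$ is admissible. The remaining coefficients then solve a finite polynomial system with tame coefficients.

Call a state \emph{reachable} if a $T$-path leads to it from a high state. If $y_b$ occurs in a non-linear monomial, all $(b,n)$, $n\ge0$, are reachable. So the reachable coefficients satisfy a closed system. Delete from $\Phi_a(\bw,u,0)$ the term $u^0$, and the finitely many terms $u^{n+1}$ with $(a,n)$ not reachable. The inputs remain algebraic and admissible, and neither $A$ nor $\Delta^MY$ changes.

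We have $(\deg_y\Phi)\,Y\succeq TY$. Iterating along fixed walks gives, for high states with $|n-n'|\le1$, for every input $S$, and for each large $k$,
\begin{equation}\label{dom}
Y_{a,n}\succeq\mathfrak m\,Y_{b,n'},\qquad Y_{a,m+k}\succeq\mathfrak m\,S_m\quad(m\ge0),\qquad Y_{a,n}\succeq\mathfrak m\,Y_{a,n}^2 .
\end{equation}
Here each $\mathfrak m$ is a non-zero monomial in $\bw$. In the first two inequalities it ranges over a finite set as $n$ and $m$ vary.

Fix $\bw_*$ at which some high coefficient is finite. By (\ref{dom}), the series $\Delta^MY_a(\bw_*,\cdot)$ have a common radius of convergence $\sigma\in(0,\infty)$. Let $\chi(r)$ be the Perron root of $A(\bw_*,r)/r$, with positive left eigenvector $\ell_r$.

\begin{lemma}\label{apriori}
The series $A$, $Y$ and $\Sigma$ are finite at $(\bw_*,\sigma)$, and $\chi(\sigma)\le1$.
\end{lemma}
\begin{proof}
For fixed $L$ and large $n$ we have $Y_n\ge\sum_{j\le L}A_jY_{n+1-j}$. This is because at most one factor of a term in $[u^{n+1}]\Phi$ has degree $n+1-L$ or more. For $r<\sigma$ the tails $U_n=\sum_{k\ge n}r^kY_k$ therefore satisfy
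\[
U_n\ge\Big(\sum_{j\le L}A_jr^{j-1}\Big)U_{n+1}.
\]
For large $L$ the matrix is irreducible. Let $\chi_L(r)$ be its Perron root. Then $U_n=O(\chi_L(r)^{-n})$, so $\sigma\ge r\chi_L(r)$. Letting $r\uparrow\sigma$ and then $L\to\infty$ shows that $A(\sigma)$ is finite and $\chi(\sigma)\le1$.

By non-linearity and (\ref{dom}), $\Delta^MY$ and $\Sigma$ are finite at $\sigma$. All reachable coefficients are finite as well. The others solve a finite linear system whose matrix is a principal submatrix of $T$. Its spectral radius is below $1$, since the walk on $E\times\Z$ is irreducible and has the subinvariant measure $(\sigma^n\ell_\sigma)_n$.
\end{proof}

If $r<\sigma$ and $\chi(r)<1$, then $T$ is a contraction for the norm $\sum r^n\ell_r|Y_n|$. The implicit function theorem then shows that, for $\bw\le\bw_*$ near $\bw_*$,
\begin{equation}\label{ift}
\text{$Y$ is a holomorphic function of the inputs, all taken in $\W_r$.}
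\end{equation}

\subsection{Three cases}
Put $c=\Phi(\bw,0,Y_0)$. Then $Y(\bw,u)$ is a zero of the polynomial map
\[
p(y)=\Phi(\bw,u,y)-uy-c .
\]
We regard $p$ as a point of a finite-dimensional space, and write $p_*,y_*$ for the values at $(\bw_*,\sigma)$. The derivative of $p_*$ at $y_*$ is $-K(\sigma)$. If $\chi(\sigma)<1$, the zero near $y_*$ is a holomorphic function of $p$. We call this the \emph{regular case}.

Let now $\chi(\sigma)=1$. Let $\ell=\ell_\sigma$ and $\xi$ be positive left and right null vectors of $K(\sigma)$, with $\ell\xi=1$. Write $y=y_*+\theta\xi+y'$ with $\ell y'=0$, and solve $(\I-\xi\ell)p(y)=0$ for $y'$. At $p=p_*$ the remaining equation $\ell p(y)=0$ has a root of multiplicity exactly two in $\theta$, because $\ell\,\partial_y^2\Phi(\xi,\xi)>0$. By Weierstrass preparation, the zeros near $y_*$ are given by
\begin{equation}\label{fold}
y=\mathcal Y(p,\tau),\qquad\tau^2=D(p).
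\end{equation}
Here $\mathcal Y$, $D$ and $\tau=\tau(p,y)$ are holomorphic, and real for real arguments. At the base point $\partial_\tau\mathcal Y=\xi$, and the differential of $D$ is $q\mapsto-\kappa\,\ell q(y_*)$ with $\kappa>0$. On the zero set, $\det K$ equals $\tau$ times a non-vanishing factor.

Let $\phi(r)$ be the total weight, for $A(r)/r$, of the closed walks which return to a fixed vertex only at their end. For $r\le\sigma$ near $\sigma$, Schur's formula gives $|\det K|\asymp|1-\phi|$, and $1-\phi$ has the sign of $1-\chi$. As $\phi$ is a non-constant Laurent series with non-negative coefficients, it is strongly convex in $\log r$. So at $\bw_*$ and $u=\sigma e^{-x}$ we have $|\tau|\gtrsim x^2$.

Let $\beta$ be the type of $\Sigma$ in $u$ at $(\bw_*,\sigma)$, and expand $D(p)$ in $x$.
\begin{itemize}
\item If $\beta<1$, then $D\asymp x^\beta$.
\item If $\beta=3/2$, then $D=\kappa'x-e(x)$ with $e\asymp x^{3/2}$. Since $D\ge0$, we have $\kappa'>0$.
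\item If $\beta=\infty$, then $D$ is holomorphic in $x$ and vanishes to order at most $4$. The order is odd, since otherwise $\tau$ and $Y$ would continue holomorphically to $\sigma$.
\end{itemize}
This leaves two possibilities. In the \emph{fold case}, $|\tau|\asymp x^{(\beta\wedge1)/2}$. Then $\phi'(\sigma)=\infty$, so $\chi<1$ just below $\sigma$. In the \emph{cusp case}, $\beta=\infty$ and $D$ has a triple zero. Then $\phi'(\sigma)=0$, so $\chi>1$ just below $\sigma$. Thus (\ref{ift}) holds for all $r<\sigma$ near $\sigma$, except in the cusp case.

\subsection{The cusp case}
\begin{lemma}\label{spectrum}
In the cusp case, $\sum_iB(u)^i$ converges for $|u|<\sigma$. The number $\sigma$ is a simple eigenvalue of $R$, with left eigenvector $\ell$, and all other eigenvalues have smaller modulus.
\end{lemma}
\begin{proof}
As in \cite{dikm}, we first add killing. Replace $A$ by $qA$ with $q<1$. Iteration of (\ref{R}) gives $\ell R_q\le q\sigma\ell$. The positive vector $\ell'=\ell(\sigma\I-R_q)$ satisfies $\ell'(\I-B_q(\sigma))=(1-q)\sigma\ell>0$ by (\ref{WH}). So $B_q(\sigma)$ has spectral radius below $1$. As $q\uparrow1$, we have $R_q\uparrow R$ and $B_q\uparrow B$. Since $\det K\not\equiv0$, Hurwitz's theorem shows that $\det(\I-B)$ has no zero in $|u|<\sigma$. The first claim follows by Perron--Frobenius theory.

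The equation $q\chi(r)=1$ has a root which tends to $\sigma$, and this root is an eigenvalue of $R_q$. So $\sigma$ is an eigenvalue of $R$. A left eigenvector of $R$ with eigenvalue $u$ is a null vector of $K(u)$ by (\ref{R}). If $|u|=\sigma$, Wielandt's theorem gives $(u/\sigma)^e=1$ for the gain $e$ of every closed walk. Hence $u=\sigma$, and the vector is a multiple of $\ell$. Finally, the powers of $R/\sigma$ are bounded, so $\sigma$ has no longer Jordan chain.
\end{proof}

Let $\eta\ge0$ satisfy $R\eta=\sigma\eta$ and $\ell\eta=1$. Fix $r<\sigma<\sigma'$ close to $\sigma$. We regard the inputs as a parameter $\Phi$ with components in $\W_{\sigma'}$, and write $\Phi_*$ for its value at $\bw_*$.

\begin{lemma}\label{cusp}
Let $0\preceq\Phi\preceq\Phi_*$ with $\delta=\|\Phi_*-\Phi\|_{\sigma'}$ small, and let $Y$ be the corresponding solution. There is $s\ge0$, tending to $0$ with $\delta$, such that
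\begin{equation}\label{cuspeq}
Y=\mathcal C(\Phi,s^3),\qquad s^2=\mathcal A(\Phi,s^3),\qquad\tau^2=V\cdot(v+s)^2(2s-v).
\end{equation}
Here $\mathcal A$ and $\mathcal C$ are holomorphic, and $\mathcal C$ has components in $\W_r$. The derivative of $\mathcal C$ in its last argument at $(\Phi_*,0)$ has a positive high coefficient. Further, $V$ is holomorphic and positive at the base point, and $v=u-u_0$ with $u_0=\sigma+O(\delta)$. Finally,
\[
s^2=\Lambda(\Phi_*-\Phi)+O(\delta^{3/2}),
\]
where the linear functional $\Lambda$ is positive on each monomial of $\Phi_*$.
\end{lemma}
\begin{proof}
As $\delta\to0$, $Y$ converges in $\W_\sigma$ to the solution $Y_*$ for $\Phi_*$. Weierstrass preparation in $u$ gives
\[
D(p)=V\cdot(-v^3+3\gamma_1v+2\gamma_0),\qquad v=u-u_0,
\]
with $u_0,\gamma_0,\gamma_1$ holomorphic in $(\Phi,c)$. At the base point $V>0$ and $\partial_c\gamma_0=\kappa_1\ell$ with $\kappa_1>0$.

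Decreasing one coefficient of $\Phi_*$ by $\ep$ decreases each high coefficient of $Y$ by at least a constant times $\ep$, by the argument for (\ref{dom}). Hence it gives
\begin{equation}\label{gap}
1-\chi_\Phi(\sigma)\gtrsim\ep .
\end{equation}
In particular $\chi_\Phi(\sigma)<1$ if $\Phi\ne\Phi_*$. So $\chi_\Phi(u^-)=1$ for some $u^-<\sigma$ tending to $\sigma$. At this point $\tau$ is holomorphic in $u$ and vanishes, so the cubic has a double root. With $s=u_0-u^-$ this means
\[
\gamma_1=s^2,\qquad\gamma_0=s^3,
\]
which is the last formula in (\ref{cuspeq}). Since $\tau^2\ge0$ at $u=\sigma$, we have $s>0$. For $\Phi=\Phi_*$ take $s=0$.

The equation $\gamma_0=s^3$ controls $\ell c$. The other equations for $c$ come from the zeros of $\det K$ inside the circle $|u|=r$. These may be multiple, and we treat them together. On the circle $K$ is invertible. So $uy=\Phi(u,y)-c$ has a unique solution $\hat Y(\Phi,c)$ near $Y_*$ in the Wiener algebra of the circle. It is holomorphic in $(\Phi,c)$, and $\partial_c\hat Y=-K^{-1}$ at the base point. With $B$ taken at $\Phi_*$, put
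\[
J(\Phi,c)=\frac1{2\pi i}\oint_{|u|=r}(\I-B(u))\,\hat Y(\Phi,c)(u)\,\mathrm du .
\]
For the true value of $c$ we have $\hat Y=Y$, so $J=0$. By (\ref{WH}) and Lemma~\ref{spectrum},
\[
\partial_cJ=-\frac1{2\pi i}\oint_{|u|=r}(u\I-R)^{-1}\mathrm du=-(\I-\eta\ell).
\]
Thus the equation $\gamma_0\eta-J=s^3\eta$ has the invertible Jacobian $\I-\eta\ell+\kappa_1\eta\ell$. It determines $c$ as a holomorphic function of $(\Phi,s^3)$, with derivative $\eta/\kappa_1$ in the last argument. Substitution into $\hat Y$, projected onto $\W_r$, and into $\gamma_1$ gives $\mathcal C$ and $\mathcal A$. The derivative of $\mathcal C$ is
\[
-K^{-1}\eta/\kappa_1=\frac{(\I-B(u))^{-1}\eta}{\kappa_1(\sigma-u)}\succeq\frac{\eta}{\kappa_1(\sigma-u)} .
\]

Expanding $\mathcal A$ gives $s^2=\Lambda(\Phi_*-\Phi)+O(\delta^2+s^3)$, so $s^2=O(\delta)$ and $u_0=\sigma+O(\delta)$. Clearly $\Lambda\ge0$ on each monomial of $\Phi_*$. Suppose that it vanishes on one, and decrease that coefficient by $\ep$. Then $s=O(\ep)$, so $\tau=O(\ep^{3/2})$ at $u=\sigma$. This contradicts (\ref{gap}), because $|\tau|\asymp|\det K|\asymp1-\chi_\Phi(\sigma)$.
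\end{proof}

\subsection{Proof of Proposition~\ref{nonlin}}
Let $S=\Delta^MY_a$. The entries of $S(X)$ are algebraic, by Lagrange interpolation at the eigenvalues of a generic matrix. So (T1) follows from Lemma~\ref{alg}.

\medskip\noindent\underline{Step 1}: (T2). By Lemma~\ref{jordan} it suffices to find the types of the high coefficients and of
\[
H_j(\bw,u)=\sum_{n\ge l}n^jY_{a,n}(\bw)u^n,\qquad l\ge M .
\]
Let $t$ be one of the variables $\bw$. We may assume that $\Sigma$ depends on $t$. Let $\alpha$ be its type in $t$ for $u<\sigma$, as in Lemma~\ref{alg}(b).

\emph{Coefficients, and points $u<\sigma$.} The type in $u$ is $\infty$. In the variable $t$, (\ref{dom}) and Lemma~\ref{alg}(b) supply the lower bounds for the comparison principle. In the regular and fold cases (\ref{ift}) therefore gives type $\alpha$.

In the cusp case $\delta\asymp x^{\alpha\wedge1}$. Finitely many coefficients carry this order, so Lemma~\ref{cusp} gives $s^2\asymp\delta$. If $\alpha<\infty$, the term $s^3$ does not affect the upper bounds, and the type is again $\alpha$. If $\alpha=\infty$, then $d_2=O(x^{3/2})$ for all the series considered. This order is attained by one high coefficient, and hence by all of them, by (\ref{dom}). So the type is $3/2$.

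\emph{The point $u=\sigma$, regular case.} If $H_j$ is finite, then so is $\sum(n+1)^j\Sigma_nu^n$, by (\ref{dom}). Differentiating the holomorphic zero of $p$ and using (\ref{ift}), we see that $H_j$ is a holomorphic function of $u$, of the inputs in $\W_r$, and of their derivatives of order at most $j$ at $u$. By (\ref{dom}) and the comparison principle, it has the same types as $\sum(n+1)^j\Sigma_nu^n$. This series is tame, as it is a positive combination of entries of $\Sigma$ evaluated at a Jordan block.

\emph{The point $u=\sigma$, fold case.} By (\ref{fold}), $H_0$ has type $(\beta\wedge1)/2$ in $u$, and $H_j=\infty$ for $j\ge1$. In the variable $t$, put $\delta=\|\Phi_*-\Phi\|_\sigma$ and $Z=Y_*-Y\succeq0$. By (\ref{ift}), $c$ and each coefficient of $Y$ vary by $O(\delta)$. Hence (\ref{fold}) gives $\|Z\|_\sigma\lesssim\delta^{1/2}$.

For the reverse bound take $r<\sigma$ with $\chi(r)<1$, and let $\omega_n=(\sigma^n\ell-Cr^n\ell_r)^+$. Choose $C$ so large that $\omega_n=0$ for $n<M$. Then $\omega T\ge\omega$. Replacing $\omega$ by $\omega T^k$ for large $k$ preserves this inequality and the bound $\omega_n\le\sigma^n\ell$, and makes $\omega_{b,n}\asymp\sigma^n$ on all reachable states. Apply $\omega$ to
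\[
Z=TZ+\Delta\big((\Phi_*-\Phi)(Y)\big)+O(\|Z\|_\sigma^2).
\]
The middle term contributes at least a constant times $\delta$, so $\delta\lesssim\|Z\|_\sigma^2$. Thus $|\tau|\asymp\delta^{1/2}$ and $d_1H_0\asymp\delta^{1/2}$. As $\Sigma$ is tame, the type lies in $\frac12\M$.

\emph{The point $u=\sigma$, cusp case.} At $\bw_*$ we have $\tau=\pm\sqrt V(\sigma-u)^{3/2}$. So $H_0$ and $H_1$ have types $3/2$ and $1/2$ in $u$, and $H_j=\infty$ for $j\ge2$. In the variable $t$ we have $s\asymp\delta^{1/2}$, and $v=O(\delta)$ at $u=\sigma$. So (\ref{cuspeq}) gives $|\tau|\asymp s^{3/2}$ and $|\partial_u\tau|\asymp s^{1/2}$. By (\ref{fold}), $H_0$ and $H_1$ have types $\frac34(\alpha\wedge1)$ and $\frac14(\alpha\wedge1)$, which lie in $\M$.

\medskip\noindent\underline{Step 2}: (T3). Let a non-zero entry of $S(X)$ be finite along an arc $(\bw(\ep),X(\ep))$. Then a high coefficient is finite along the arc. By the last inequality in (\ref{dom}) it is finite at $\bw_*$, so the preceding analysis applies.

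By Lemma~\ref{alg}(c), the inputs are holomorphic functions of some $\ep^{1/6^k}$. In the cusp case, Weierstrass preparation turns $s^2=\mathcal A(\Phi,s^3)$ into a quadratic equation over $\LL$, so $s\in\LL$. Thus in all cases $Y$ is a holomorphic function of some $\ep^{1/6^k}$, with components in $\W_r$, for $r<\sigma$.

Next let $\lambda(\ep)$ be an arc tending to $\sigma$. At $u=\lambda$ the coefficients of $p$ lie in $\LL$, by (T3) for the inputs. Solving $p=0$ requires at most a square root, so $S(\bw(\ep),\lambda)\in\LL$. The same holds for its finite $u$-derivatives. Indeed, by semialgebraicity, left difference quotients with step $\ep^L$ approximate a derivative to any prescribed order in $\ep$ when $L$ is large.

Restrict $X$ to the vertices on paths contributing to the given entry. Its spectral radius is at most the radius of convergence $\sigma(\ep)$ of $S(\bw(\ep),\cdot)$. Moreover $\sigma(\ep)\to\sigma$. To see this, apply Lemma~\ref{apriori} at $\bw(\ep)$ and pass to the limit: by Fatou's lemma, $A(\bw_*,\cdot)$ is finite at $\lim\sigma(\ep)$.

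Choose $r<\sigma$ larger than the moduli of all eigenvalues of $X(0)$ other than $\sigma$. The distinct eigenvalues $\lambda_i$ of $X(\ep)$ outside $|u|=r$ are Perron roots of primitive blocks. They are simple within their blocks, so they are arcs tending to $\sigma$. The given entry of $X^n$ equals that of
\[
\frac1{2\pi i}\oint_{|u|=r}u^n(u\I-X)^{-1}\mathrm du
\]
plus $\sum_iq_i(n)\lambda_i^n$, with polynomials $q_i$ over $\LL$. Multiply by $S_n$ and sum. Each part converges, since the dominant one is comparable to the whole. The integral lies in $\LL$ by the expansion in $\W_r$. The other parts are combinations over $\LL$ of derivatives of $S$ at the $\lambda_i$. This proves (T3). \qed

\section{Systems with a Prescribed Exponent}
It remains to prove the converse part of Theorem~\ref{main}. Tutte's equation for planar maps \cite{tutte} is the positive equation
\begin{equation}\label{maps}
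M=1+z(1+u)^2M^2+z(1+u)(M+\Delta M).
\end{equation}
Its solution has
\[
M_0(z)=\frac{18z-1+(1-12z)^{3/2}}{54z^2},
\]
which gives the exponent $3/2$. Note that $M_0(1/12)=4/3$ and $M_0'(1/12)=16$.

\emph{The exponent $2/3$.} In (\ref{maps}) rename the unknown $F$, and replace $z$ by $zF_0$. Then $t=zF_0$ satisfies $z=t/M_0(t)$. The right side increases on $[0,1/12]$ to the value $1/16$, and its derivative vanishes only at $1/12$. Hence $1/16-z\sim C(1-12t)^{3/2}$ with $C>0$, and $F_0$ has exponent $2/3$.

\emph{The exponent $3/4$.} Add to (\ref{maps}) the equation $F=zM+\frac{12}5z\Delta F$. Then $F_0=zM(z,12z/5)$. With $v=1+u$, (\ref{maps}) is a quadratic equation for $M$ with discriminant
\[
(zv^2-u)^2-4zuv^2\big(u-zvM_0(z)\big).
\]
At $z=1/12$ this equals $(1-5u)^3(3+u)/432$. Its $z$-derivative at $(1/12,1/5)$ also vanishes. Along $u=12z/5$ it is therefore asymptotic to a positive multiple of $(1-12z)^{3/2}$, which comes from $M_0$. So $F_0$ has exponent $3/4$.

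\emph{All other exponents.} Let $f$ and $g$ be boundary terms of positive systems, with radii $\rho,\rho'$ and exponents $\alpha\in(0,1)$ and $\alpha'<1$. Replace $z$ by $\kappa zf(z)$ in the system for $g$, where $\kappa\rho f(\rho)=\rho'$, and adjoin the system for $f$. The result has the form (\ref{sys}), and $g(\kappa zf(z))$ has exponent $\alpha\alpha'$. This yields all of $\M\setminus\{1\}$. Finally, $(1-z)^{-m}$ solves a positive system and $1/6=(2/3)^3(3/4)^2$. So the same construction yields every $-m/6^k$. \qed

\end{document}
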